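\documentclass[11pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{thmJ}{Theorem J}
\newtheorem*{thmG}{Theorem G}
\newtheorem*{thmAB}{Theorem AB}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hc}{\mathcal H^s_\infty}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{\bf A Hausdorff measure law for the lattice point remainder of ellipsoids}
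\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1934 Jarn\'{\i}k found the Hausdorff dimension of the set of ellipsoids in $\R^d$ whose lattice point remainder has a prescribed exponent $\theta$. His theorem concerns diagonal quadratic forms in which every coefficient is repeated at least four times. We treat the space of all diagonal forms and the space of all positive definite forms. In both cases the dimension is $1+N(1-2/(d-\theta))$, where $N$ is the number of coefficients, whenever $\min\{d/2+6,\,3d/4+1\}<\theta<d-2$. The formula is false at $\theta=(d-1)/2$, so this range is optimal up to an interval of bounded length. The formula follows from a zero--infinity law for Hausdorff measure. The same law holds for forms with large gaps between their values.
\end{abstract}

\noindent{\small 2020 {\it Mathematics Subject Classification}\/: Primary 11P21, 11J83; Secondary 28A78, 11K60}

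\section{Introduction}

This paper addresses the following question: how large is the set of ellipsoids for which the error in counting lattice points has a given order? Jarn\'{\i}k \cite{J34} answered it for a special family of ellipsoids, in one of the earliest uses of Hausdorff measure in number theory. Our aim is to answer it for ellipsoids with no special structure.

Let $Q$ be a positive definite symmetric $d\times d$ matrix and write $Q[x]:=x\cdot Qx$. The \emph{lattice point remainder} of $Q$ and its \emph{exponent} are
\begin{align*}
P_Q(r)&:=\#\{m\in\Z^d:Q[m]\le r^2\}-\operatorname{vol}\{x\in\R^d:Q[x]\le r^2\},\\
\theta(Q)&:=\inf\{\theta: P_Q(r)=O(r^\theta)\text{ as }r\to\infty\}.
\end{align*}
Landau showed that $\theta(Q)\ge(d-1)/2$ for every $Q$; see \cite{IKKN} for the history. For $d\ge5$ we always have $P_Q(r)=O(r^{d-2})$. This is due to Jarn\'{\i}k \cite{J28} for diagonal forms, to Bentkus and G\"otze \cite{BG97} for $d\ge9$ and to G\"otze \cite{Go} in general. Rational forms have $\theta(Q)=d-2$, while almost all diagonal forms have $\theta(Q)\le d/2$, again by \cite{J28}.

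Hausdorff dimension is the natural way to measure the sets of forms with intermediate exponents. In our notation, the theorem of \cite{J34} reads as follows.

\begin{thmJ}
Let $d=d_1+\dots+d_\sigma$, where $\sigma\ge2$ and every $d_j\ge4$. Consider the diagonal forms with positive coefficients $\alpha_1,\dots,\alpha_\sigma$, where $\alpha_j$ is repeated $d_j$ times and $\alpha_1=1$. If $d-2\sigma<\theta<d-2$, then the set of $(\alpha_2,\dots,\alpha_\sigma)$ with $\theta(Q)=\theta$ has Hausdorff dimension
\[
\sigma\Big(1-\frac2{d-\theta}\Big).
\]
\end{thmJ}

Divi\v{s} \cite{Di} later expressed $\theta(Q)$ through the exponent of simultaneous approximation to $\alpha_2,\dots,\alpha_\sigma$, provided again that the $d_j$ are large enough. This theory is surveyed in \cite{No}. For general forms, the estimates of Bentkus and G\"otze \cite{BG99}, of G\"otze \cite{Go} and of Buterus, G\"otze, Hille and Margulis \cite{BGHM} improve on $O(r^{d-2})$ under Diophantine conditions on $Q$. They lead to upper bounds for the dimension when $\theta$ is near $d-2$. To our knowledge, however, the dimension itself has not been determined at any intermediate exponent, either for diagonal forms with independent coefficients or for general forms. The corresponding question for polygons was recently studied in \cite{Poly}.

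We treat both cases at once. Let $d\ge3$ and let $b$ be a divisor of $d$. Let $\cV$ be the space of real symmetric block diagonal matrices with $d/b$ blocks of size $b\times b$, and let $\cP\subset\cV$ be the cone of positive definite ones. Thus $b=1$ gives all diagonal forms and $b=d$ gives all forms. Put
\[
N:=\dim\cV=\tfrac12d(b+1).
\]
Given a non-decreasing function $\psi:[1,\infty)\to(0,\infty)$, consider
\[
\cE(\psi):=\Big\{Q\in\cP:\ |P_Q(r)|>\frac{r^{d-2}}{\psi(r)}\ \text{ for arbitrarily large }r\Big\}.
\]
Our main result is the following, in which $\cH^{s}$ denotes $s$-dimensional Hausdorff measure.

\begin{theorem}\label{main}
Let $\psi$ be as above, let $0<s<N-1$ and suppose that
\begin{equation}\label{H}
\frac{2N}{N-s}\,\min\Big\{2,\frac{N-1}{s}\Big\}<\frac d2-2 .
\end{equation}
Then every ball $B\subset\cP$ satisfies
\[
\cH^{s+1}\big(B\cap\cE(\psi)\big)=
\begin{cases}
0&\text{if }\ \sum_{r=1}^\infty\psi(r)^{N-s}\,r^{-2s-1}<\infty,\\[2ex]
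\infty&\text{if }\ \sum_{r=1}^\infty\psi(r)^{N-s}\,r^{-2s-1}=\infty.
\end{cases}
\]
The divergence case holds without \eqref{H}.
\end{theorem}

\begin{remark*}
We shall see that Theorem~\ref{main} extends Jarn\'{\i}k's formula to every exponent between
\[
\theta_d:=\min\Big\{\frac d2+6,\ \frac{3d}4+1\Big\}
\]
and $d-2$. This interval is non-empty when $d\ge13$. We do not determine the dimension when $d\le12$ or when $(d-1)/2\le\theta\le\theta_d$. The latter interval has length at most $13/2$, whatever the value of $d$.
\end{remark*}

The difficulty lies in the convergence case. The remainder is controlled by the visits of the line $t\mapsto tQ$ to certain small subsets of the torus $\R^N/\Z^N$. It can be large because of one visit to a very small set, or because of very many visits to a larger one. The main new ingredient, Proposition~\ref{flow}, bounds the Hausdorff content of the set of directions that visit an \emph{arbitrary} subset of the torus frequently.

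Section~\ref{sec:cons} contains consequences of Theorem~\ref{main}. Section~\ref{sec:prep} collects the analytic estimates, Section~\ref{sec:flow} proves Proposition~\ref{flow}, and Section~\ref{sec:proof} combines them.

\section{Some consequences of Theorem \ref{main}}\label{sec:cons}

By monotonicity, the series in Theorem~\ref{main} converges if and only if
\begin{equation}\label{dyadic}
\sum_{j\ge1}\psi(2^j)^{N-s}\,2^{-2sj}
\end{equation}
does. In particular, its convergence is unaffected when $\psi(r)$ is replaced by $C\psi(C'r)$ with $C>0$ and $C'\ge1$.

\subsection{Ellipsoids with a prescribed exponent}

\begin{theorem}\label{dim}
Let $\theta_d<\theta<d-2$. Then
\[
\dim_H\{Q\in\cP:\theta(Q)=\theta\}=\dim_H\{Q\in\cP:\theta(Q)\ge\theta\}=1+N\Big(1-\frac2{d-\theta}\Big),
\]
and both sets have infinite Hausdorff measure in this dimension.
\end{theorem}

The term $1$ comes from scalar multiples of $Q$, which are normalised away in Theorem~J. At $\theta=(d-1)/2$ the second set is all of $\cP$, whereas the formula gives a number smaller than $N$. Hence some restriction such as \eqref{H} is necessary.

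\begin{proof}
Put $\beta:=d-2-\theta$ and $s:=N\beta/(\beta+2)$, so that $2N/(N-s)=\beta+2$ and $\beta(N-s)=2s$. Since $\beta+2<d/2$ and $N\ge d$, we have $0<s<N-1$. The left hand side of \eqref{H} is at most
\[
\min\{2\beta+4,\ \beta+4+4/\beta\}\le\min\{2\beta+4,\ \beta+6\},
\]
and the last quantity is less than $d/2-2$ exactly when $\theta>\theta_d$. So \eqref{H} holds for $s$, and also for all $s'$ close to $s$.

By Theorem~\ref{main}, $\cH^{s+1}(\cE(r^\beta))=\infty$, while $\cH^{s+1}(\cE(r^{\beta'}))=0$ for $0<\beta'<\beta$. Every $Q\in\cE(r^\beta)$ has $\theta(Q)\ge\theta$, and every $Q$ with $\theta(Q)>\theta$ lies in $\cE(r^{\beta'})$ for some rational $\beta'\in(0,\beta)$. Therefore the set where $\theta(Q)=\theta$ has infinite $\cH^{s+1}$-measure.

Now let $s'>s$ be close to $s$ and choose $\beta'>\beta$ with $\beta'(N-s')<2s'$. The set where $\theta(Q)\ge\theta$ is contained in $\cE(r^{\beta'})$, which is $\cH^{s'+1}$-null. This gives the upper bound.
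\end{proof}

\subsection{Gaps between values of quadratic forms}

Davenport and Lewis \cite{DL} conjectured that the gaps between consecutive values of an irrational positive definite form in $d\ge5$ variables tend to zero. This was proved in \cite{BG99} for $d\ge9$ and in \cite{Go} in general. The next statement measures the set of forms for which the gaps decay slowly. Let
\[
\cG(\psi):=\big\{Q\in\cP:\ Q[\Z^d]\cap[r^2,r^2+1/\psi(r)]=\emptyset\ \text{ for arbitrarily large }r\big\}.
\]

\begin{theorem}\label{gaps}
Theorem~\ref{main} remains true with $\cG(\psi)$ in place of $\cE(\psi)$.
\end{theorem}

If $Q$ takes no value in $[r^2,r_1^2]$, where $r_1^2=r^2+1/\psi(r)$, then $P_Q(r)-P_Q(r_1)$ is the volume of the shell between the two ellipsoids. This is at least a constant multiple of $r^{d-2}/\psi(r)$. Hence for each compact $\cK\subset\cP$ there is a constant $C$, independent of $\psi$, such that
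\begin{equation}\label{GE}
\cK\cap\cG(\psi)\subset\cE(C\psi).
\end{equation}
Thus the convergence case of Theorem~\ref{gaps} follows from Theorem~\ref{main}. The divergence case is proved in \S\ref{sec:div}.

\section{Preparations for the proof of Theorem \ref{main}}\label{sec:prep}

We identify $\cV$ with $\R^N$ by listing the entries of the blocks on and above the diagonal, starting with the top left entry. The integer matrices in $\cV$ then form $\Z^N$. Distances are taken in the supremum norm $|\cdot|$. A \emph{dyadic} number is an integer power of $2$. We use the Vinogradov symbols $\ll$, $\gg$ and $\asymp$. Implied constants may depend on $d$, on fixed exponents and on fixed bounded sets.

\subsection{Hausdorff content and mass transference}

The \emph{Hausdorff content} $\hc(A)$ is the infimum of $\sum_i(\operatorname{diam}A_i)^s$ over all countable covers $(A_i)$ of $A$. It is countably subadditive and has the same null sets as $\cH^s$. Consequently,
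\begin{equation}\label{cantelli}
\sum_j\hc(A_j)<\infty\quad\Longrightarrow\quad\cH^s\big(\limsup_{j\to\infty}A_j\big)=0.
\end{equation}

The divergence case uses two known theorems. The first is Gallagher's version \cite{Ga} of Khintchine's theorem. The second is the case of lines and power functions in a theorem of Allen and Beresnevich \cite[Theorem~1]{AB}, which extends the Mass Transference Principle of Beresnevich and Velani \cite{BV}.

\begin{thmG}
Let $n\ge2$ and let $\phi(q)\ge0$ satisfy $\sum_{q\ge1}\phi(q)^n=\infty$. Then for almost every $\omega\in\R^n$ there are infinitely many integers $q\ge1$ such that $|q\omega-p|<\phi(q)$ for some $p\in\Z^n$.
\end{thmG}

\begin{thmAB}
Let $(L_j)$ be a sequence of lines in $\R^N$, let $0<\Upsilon_j\to0$, let $0<s<N-1$ and let $B$ be a ball. Suppose that almost every $x\in B$ satisfies $\dist(x,L_j)<\Upsilon_j^{s/(N-1)}$ for infinitely many $j$. Then the set of $x\in B$ with $\dist(x,L_j)<\Upsilon_j$ for infinitely many $j$ has infinite $\cH^{s+1}$-measure.
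\end{thmAB}

\subsection{An integral bound for the remainder}

For a lattice $\Lambda$, let $\cN(\Lambda)$ be the number of $v\in\Lambda$ with $|v|\le1$. Taking differences shows that a cube of side $\delta$ contains no more points of $\Lambda$ than the cube $\{|v|\le\delta\}$. Therefore, for fixed $\delta>0$ and for $g$ in a fixed compact set of invertible matrices,
\begin{equation}\label{stable}
\#\{v\in\Lambda:|v|\le\delta\}\ \asymp\ \sum_{v\in\Lambda}e^{-\delta|v|^2}\ \asymp\ \cN(g\Lambda)\ \asymp\ \cN(\Lambda).
\end{equation}
Given $R\ge1$ and a real symmetric $d\times d$ matrix $Y$, put
\[
\Lambda_R(Y):=\big\{\big(x/R,\ R(Yx-y)\big):x,y\in\Z^d\big\},\qquad\cN_R(Y):=\cN(\Lambda_R(Y)).
\]
Then $1\le\cN_R(Y)\ll R^d$, and $\Lambda_R(Y)$ is unchanged when an integer symmetric matrix is added to $Y$. We use the same notation for matrices of other sizes.

The following lemma is a version of the theta series estimates of \cite{BG97,Go,BGHM}. We include a proof.

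\begin{lemma}\label{smoothing}
Let $\cK\subset\cP$ be compact. For $Q\in\cK$, $R\ge2$, $1\le\Psi\le R^d$ and $0\le r\le2R$ we have
\[
|P_Q(r)|\ll\frac{R^{d-2}}{\Psi}+R^{d/2}\log R+R^{d/2}\int_{1/R}^{\Psi}\cN_R(tQ)^{1/2}\,\frac{dt}t .
\]
\end{lemma}

\begin{proof}
Weight both counting measure on $\Z^d$ and Lebesgue measure on $\R^d$ by $e^{-\pi Q[x]/R^2}$. Let $\nu$ and $\nu_0$ be their images under $x\mapsto Q[x]$. Integration by parts gives
\[
|P_Q(r)|=\Big|\int_{[0,r^2]}e^{\pi u/R^2}\,d(\nu-\nu_0)(u)\Big|\ll\sup_{u\ge0}\big|(\nu-\nu_0)([0,u])\big|.
\]
Let $\vartheta(t)$ and $\vartheta_0(t)$ be the integrals of $e^{\pi itu}$ against $\nu$ and $\nu_0$. With $z:=R^{-2}-it$, Poisson summation gives
\begin{equation}\label{poisson}
\vartheta_0(t)=(\det Q)^{-1/2}z^{-d/2},\qquad\vartheta(t)=\vartheta_0(t)\sum_{k\in\Z^d}e^{-\pi Q^{-1}[k]/z}.
\end{equation}
In particular $\lambda:=\vartheta(0)/\vartheta_0(0)=1+O(R^{-d})$, so $(\lambda-1)\nu_0$ has mass $O(1)$. The measures $\nu$ and $\lambda\nu_0$ have the same mass, their first moments are $O(R^{d+2})$, and $\lambda\nu_0$ has a density bounded by $O(R^{d-2})$. We apply Esseen's smoothing inequality \cite[\S XVI.3]{Fe} to them. The range $|t|\le R^{-d-2}$ contributes $O(1)$ by the bound on first moments, and we obtain
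\[
|P_Q(r)|\ll\frac{R^{d-2}}\Psi+\log R+\int_{R^{-d-2}}^\Psi|\vartheta(t)-\vartheta_0(t)|\,\frac{dt}t .
\]
If $0<t\le1/R$, then $w:=\operatorname{Re}(1/z)\ge1/2$ and $|z|^{-2}=R^2w$. So \eqref{poisson} gives $|\vartheta(t)-\vartheta_0(t)|\ll R^{d/2}w^{d/4}e^{-cw}\ll R^{d/2}$, where $c>0$. If $t\ge1/R$, then $|\vartheta_0(t)|\ll R^{d/2}$.

It remains to show that $|\vartheta(t)|^2\ll R^d\cN_R(tQ)$. Write the two summation variables in $|\vartheta(t)|^2$ as $v\pm x/2$ and apply Poisson summation in $v$. This gives
\begin{align*}
|\vartheta(t)|^2&=\sum_{x\in\Z^d}e^{-\pi Q[x]/(2R^2)}\sum_{v\in x/2+\Z^d}e^{-2\pi Q[v]/R^2}\,e^{2\pi i\,v\cdot tQx}\\
&\ll R^d\sum_{x,y\in\Z^d}e^{-\pi Q[x]/(2R^2)}\,e^{-\pi R^2Q^{-1}[tQx-y]/2},
\end{align*}
and the last sum is $\ll\cN_R(tQ)$ by \eqref{stable}.
\end{proof}

\subsection{The large values of $\cN_R$}

For $R,X\ge1$ let
\[
F_{R,X}:=\{Y\in\cV:\cN_R(Y)\ge(R/X)^d\}.
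\]
We need to know how large this set is, and how long a line can stay in it. The first estimate rests on the volume of the cusp of the symplectic group, which also underlies the metric bounds for theta sums in \cite{CF,MW}, and on Margulis's thickening argument.

\begin{lemma}\label{cover}
There is a non-empty set $\cY\subset\R^N$ with $\#\cY\ll X^{2N}(\log2X)^d$ such that every point of $F_{R,X}$ is within distance $R^{-2}$ of $\cY+\Z^N$.
\end{lemma}

\begin{proof}
We first consider one block. Let $G:=\mathrm{Sp}_{2b}(\R)$ and let $\mu$ be the invariant probability measure on the space of lattices $g\Z^{2b}$ with $g\in G$. We claim that, for $W>0$,
\begin{equation}\label{cusp}
\mu\{\Lambda:\cN(\Lambda)\ge W\}\ll W^{-b-1}.
\end{equation}
By reduction theory \cite{Bo}, we may take $g$ in a Siegel set. Then $g=g'a$, where $g'$ lies in a fixed compact set and $a=\diag(a_1,\dots,a_b,a_1^{-1},\dots,a_b^{-1})$ is the diagonal Iwasawa component of $g$. Moreover, the numbers
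\[
v_k:=(a_k/a_{k+1})^k\quad(1\le k<b),\qquad v_b:=a_b^{\,b}
\]
are bounded above. Haar measure on the Siegel set projects to a multiple of
\[
\prod_{i=1}^b a_i^{2(b-i+1)}\frac{da_i}{a_i},\qquad\text{that is, of}\qquad\prod_{k=1}^bv_k^{2b-k+1}\frac{dv_k}{v_k}.
\]
By \eqref{stable}, $\cN(g\Z^{2b})\asymp(a_1\cdots a_b)^{-1}=(v_1\cdots v_b)^{-1}$. Integrating first over $v_b\ll(Wv_1\cdots v_{b-1})^{-1}$ leaves $W^{-b-1}\prod_{k<b}v_k^{b-k}\,dv_k/v_k$. The remaining integral converges, and \eqref{cusp} follows.

For a symmetric $b\times b$ matrix $Y$ we have $\Lambda_R(Y)=g_Ru(Y)\Z^{2b}$, where
\[
g_R:=\begin{pmatrix}R^{-1}I&0\\0&RI\end{pmatrix},\qquad u(Y):=\begin{pmatrix}I&0\\Y&I\end{pmatrix}.
\]
Let $\Pi$ be a compact neighbourhood of the identity in the block upper triangular subgroup of $G$. The sets $g_R\Pi g_R^{-1}$ with $R\ge1$ lie in one compact set. Hence $\cN(g_R\,p\,u(Y)\Z^{2b})\asymp\cN_R(Y)$ for $p\in\Pi$. The map $(p,Y)\mapsto p\,u(Y)$ gives coordinates on an open subset of $G$, and a compact subset of $G$ maps to the space of lattices with bounded multiplicity. As $\mu$ is invariant under $g_R$, it follows from \eqref{cusp} that the $Y$ in a fixed bounded set with $\cN_R(Y)\ge W$ have Lebesgue measure $\ll W^{-b-1}$.

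Next, $\Lambda_R(Y+Y')=u(R^2Y')\Lambda_R(Y)$, so $\cN_R$ varies by a bounded factor on balls of radius $R^{-2}$. Let $H\ge1$ and take a maximal $R^{-2}$-separated subset of the set of $Y$ in the unit cube with $\cN_R(Y)\ge R^b/H$. Comparing volumes, its cardinality is
\[
\ll R^{b(b+1)}(H/R^b)^{b+1}=H^{b+1}.
\]

Finally, let $Y\in F_{R,X}$ have blocks $Y_i$, and let $H_i\ge1$ be the least dyadic number with $\cN_R(Y_i)\ge R^b/H_i$. Since $\cN_R(Y)=\prod_i\cN_R(Y_i)$, we have $\prod_iH_i\ll X^d$. There are $\ll(\log2X)^d$ such tuples $(H_i)$, and each requires $\ll\prod_iH_i^{b+1}\ll X^{2N}$ points.
\end{proof}

The second estimate is a weak type form of the mean value bounds in \cite{Go,BGHM}. We give a direct proof, using a gap principle in the spirit of \cite{BG97,Go}.

\begin{lemma}\label{time}
Let $\cK\subset\cP$ be compact. For $Q\in\cK$ and any interval $I$ of length $1$, the set $\{t\in I:tQ\in F_{R,X}\}$ has Lebesgue measure $\ll X^2/R^2$.
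\end{lemma}

\begin{proof}
We may assume that $R>1$. Suppose that $tQ\in F_{R,X}$, and let $\lambda_1$ be the least norm of a non-zero vector of $\Lambda_R(tQ)$. By Minkowski's theorem, $\lambda_1\le1$. The standard symplectic form takes integer values on this lattice. Hence its vectors of norm at most $1/(2d)$ span an isotropic subspace, which has dimension at most $d$. These vectors are $\lambda_1$-separated, so \eqref{stable} gives $\cN_R(tQ)\ll\lambda_1^{-d}$. Thus $\lambda_1\le CX/R$ for some constant $C$. A non-zero lattice vector with $x=0$ has norm at least $R>1$. So there are $x,y\in\Z^d$ with
\[
0<|x|\le CX,\qquad|tQx-y|\le CX/R^2 .
\]

For dyadic $D\in[1,CX]$, let $S_D$ be the set of $t$ having such a pair with $D\le|x|<2D$. Let $t,t'\in S_D$ have pairs $(x,y)$ and $(x',y')$, and suppose that
\[
\frac{C'X}{DR^2}\le|t-t'|\le\frac{c'}{D^2},
\]
where $C'$ is a large constant and $c'$ is a small one. Then
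\[
x\cdot y'-x'\cdot y=(t'-t)\,x\cdot Qx'+O(DX/R^2)=(t'-t)\big(x\cdot Qx'+O(D^2/C')\big).
\]
The left hand side is an integer and the right hand side is $O(c')$, so both vanish. Hence $|x\cdot Qx'|\ll D^2/C'$, and so $|x\cdot Qx'|<d^{-1}(Q[x]Q[x'])^{1/2}$. No $d+1$ vectors in $\R^d$ are pairwise related in this way, since their normalised Gram matrix would be strictly diagonally dominant and therefore invertible.

It follows that $S_D$ meets each interval of length $c'/D^2$ in a set covered by $d$ intervals of length $2C'X/(DR^2)$. Thus $S_D\cap I$ has measure $\ll DX/R^2$. Summing over $D$ completes the proof.
\end{proof}

\section{A covering estimate for linear flows}\label{sec:flow}

This section does not involve quadratic forms. The proposition below concerns lines that come within $\rho$ of one of $J$ given points on a torus, on average once in every $\ell$ units of time.

\begin{proposition}\label{flow}
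Let $n\ge1$, $0<s<n$ and $\ve>0$, and let $\Omega\subset\R^n$ be bounded. Put
\[
h:=n+1-s,\qquad\kappa:=\min\{2,n/s\}.
\]
Let $\cY\subset\R^{n+1}$ consist of $J\ge1$ points, let $\cZ:=\cY+\Z^{n+1}$, and let $\rho>0$, $T\ge1$ and $0<\ell\le T$. Let $E$ be the set of $\omega\in\Omega$ for which there is a $1$-separated set of at least $T/\ell$ numbers $t\in[T,2T]$ with $\dist((t,t\omega),\cZ)\le\rho$. Then
\[
\hc(E)\ll J^{\kappa+\ve}\,\ell^{\,h}\rho^s,
\]
where the implied constant depends only on $n$, $s$, $\ve$ and $\Omega$.
\end{proposition}

The bound with $J^2$ comes from the difference of two nearby visits. By itself it would give Theorem~\ref{dim} only for $\theta>3d/4+1$. To bring the exponent of $J$ close to $1$, we use the differences between one visit and several others, at widely separated scales. The next lemma supplies them.

\begin{lemma}\label{scales}
Let $K\ge2$, let $L,\ell>0$ and let $j\ge1$ be an integer. Let $S$ be a $\frac12$-separated subset of an interval of length $L$, with
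\[
\#S\ge\max\{L/\ell,\ 2(10K)^{j-1}\}.
\]
Then there are $\tau_0\in S$ and dyadic numbers $\frac12\le U_1<\dots<U_j\le L$ with $U_{i+1}\ge KU_i$ such that, for $1\le i\le j$,
\[
\#\{\tau\in S:U_i\le|\tau-\tau_0|<2U_i\}\ge\max\{1,\ 2^{-j-1}U_i/\ell\}.
\]
\end{lemma}

\begin{proof}
Put $m:=\#S$. Let $I$ be a shortest closed interval containing more than $m/2$ points of $S$, and let $D\in[\frac12,L]$ be its length. By minimality, for \emph{every} $\tau_0\in S$ at least $m/2$ points of $S$ lie at distance at least $D/2$ from $\tau_0$. Each such distance belongs to some $[U,2U)$ with $U\ge\frac12$ dyadic and $D/4<U\le L$. These numbers $U$ sum to at most $2L$. So for one of them, which we call $U_j$, the number of corresponding points is at least $mU_j/(4L)\ge U_j/(4\ell)$. In particular it is at least $1$. This settles the case $j=1$.

For $j\ge2$, cut $I$ into $\lceil4K\rceil\le5K$ intervals of equal length $L'$. One of them contains a subset $S'$ of $S$ with
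\[
\#S'\ge\frac{mL'}{2D}\ge\max\Big\{\frac{L'}{2\ell},\ 2(10K)^{j-2}\Big\}.
\]
By induction, applied to $S'$, $L'$ and $2\ell$, we find $\tau_0$ and $U_1,\dots,U_{j-1}$. Now choose $U_j$ for this $\tau_0$ as above. Then $KU_{j-1}\le KL'\le D/4<U_j$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{flow}]
We may assume that $E\ne\emptyset$, which forces $\ell\ge\frac12$. Since $\hc(\Omega)\ll1$, we may also assume that $\rho\le\frac14$.

Put $C_0:=2+2\sup_\Omega|\omega|$. Say that a point $(\tau,p)\in\R\times\R^n$ \emph{fits} $\omega$ if $|\tau\omega-p|\le C_0\rho$, and call $\tau$ its \emph{time}. Each $\omega\in E$ gives a set $Z(\omega)\subset\cZ$ of at least $T/\ell$ points, whose times are $\frac12$-separated and lie in $[T/2,3T]$. Every point of $Z(\omega)$ fits $\omega$, and so does the difference of any two of them.

Write $\cC(A,\delta)$ for the least number of cubes of side $\delta$ that cover $A$. We use two simple facts, valid for $U\ge\frac12$.
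\begin{itemize}
\item[\bf(F1)] A coset of $\Z^{n+1}$ contains $\ll U^{n+1}$ points with $|\tau|\le3U$ that fit some $\omega\in\Omega$.
\item[\bf(F2)] Let $W$ be a set of points with $|\tau|\ge U/2$. If each $\omega\in A$ is fitted by at least $m>0$ points of $W$, then $\cC(A,\rho/U)\ll\#W/m$.
\end{itemize}
The first is immediate. For the second, take a maximal $\rho/(2U)$-separated subset of $A$ and note that a point of $W$ fits only $O(1)$ of its elements.

\medskip
\noindent{\bf Step 1: the bound with $J^2$.}
Each $\omega\in E$ is fitted by a point of $\cZ\cup(\cZ-\cZ)$ with time in $[\frac12,6\ell]$. Indeed, if $T<2\ell$ we take any point of $Z(\omega)$. Otherwise we take the difference of the two points of $Z(\omega)$ that are closest in time. At most $2J^2$ cosets are involved, so (F1) and (F2) give
\[
\hc(E)\ll\sum_{\substack{1/2\le U\le6\ell\\U\text{ dyadic}}}J^2U^{n+1}(\rho/U)^s\ll J^2\ell^{\,h}\rho^s .
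\]

For the other bound, fix a small $\eta>0$ and an integer $k$ with $\eta(1-1/h)(k-1)\ge1$. This is possible because $h>1$. Put $K:=2J^{(1+\eta)/s}$. If $\eta$ is small enough in terms of $\ve$, it suffices to prove that
\begin{equation}\label{goal}
\hc(E)\ll K^n(\log K)^k\,\ell^{\,h}\rho^s .
\end{equation}
This is trivial if $K\rho>1$, so we assume that $K\rho\le1$. Define
\[
q_0:=\ell\,(JK^{-s})^{1/h}\le\ell,\qquad\Theta:=JK^{-n}\ell/q_0 .
\]
Then
\begin{equation}\label{Theta}
JK^{n-s}\le K^n,\qquad K^{n-s}\Theta=(JK^{-s})^{1-1/h}\le J^{-1/(k-1)}.
\end{equation}

\medskip
\noindent{\bf Step 2: removing early returns.}
Let $E_0$ be the set of $\omega\in\Omega$ such that $|q\omega-p|\le2(C_0+3)K\rho$ for some integer $1\le q\le q_0$ and some $p\in\Z^n$. Then
\[
\hc(E_0)\ll\sum_{q\le q_0}q^n(K\rho/q)^s\ll q_0^h(K\rho)^s=J\ell^{\,h}\rho^s,
\]
which is acceptable for \eqref{goal}. Put $\Omega':=\Omega\setminus E_0$ and $E':=E\setminus E_0$. We now have a third fact.
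\begin{itemize}
\item[\bf(F3)] Let $B$ be a cube of side at most $K\rho/U$ that meets $\Omega'$. A coset of $\Z^{n+1}$ contains $\ll1+U/q_0$ points with $|\tau|\le3U$ that fit some $\omega\in B$.
\end{itemize}
To see this, fix $\omega_0\in B\cap\Omega'$. All the points in question satisfy $|\tau\omega_0-p|\le(C_0+3)K\rho$. Two distinct times differ by an integer, and this integer exceeds $q_0$ because $\omega_0\notin E_0$. Each time occurs for $O(1)$ values of $p$ because $K\rho\le1$.

\medskip
\noindent{\bf Step 3: conditions at several scales.}
For $y\in\cY$ and dyadic $U\ge\frac12$, let $G(y,U)$ be the set of $\omega\in\Omega'$ fitted by at least $\max\{1,2^{-k-4}U/\ell\}$ points of $\cZ-y$ with $U\le|\tau|<2U$. For $1\le j\le k$, let $A_j(y,L)$ be the union of the sets
\[
G(y,U_1)\cap\dots\cap G(y,U_j)
\]
over all dyadic $\frac12\le U_1<\dots<U_j\le L$ with $U_{i+1}\ge KU_i$. We claim that, for $L\ll K^k\ell$,
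\begin{equation}\label{Aj}
\cC\big(A_j(y,L),\rho/L\big)\ll J\ell\,L^n\,\Theta^{j-1}(\log K)^k .
\end{equation}

Fix $U_1,\dots,U_j$, and let $\cC_i$ be the covering number of $G(y,U_1)\cap\dots\cap G(y,U_i)$ at scale $\rho/U_i$. By (F1) and (F2),
\[
\cC_1\ll JU_1^n\min\{U_1,\ell\}.
\]
Cut each cube of side $\rho/U_i$ into $\ll(U_{i+1}/(KU_i))^n$ cubes of side at most $K\rho/U_{i+1}$. By (F3) and (F2), the part of $G(y,U_{i+1})$ in one of these is covered by
\[
\ll\frac{J(1+U_{i+1}/q_0)}{\max\{1,U_{i+1}/\ell\}}\ll\frac{J\ell}{q_0}
\]
cubes of side $\rho/U_{i+1}$. Hence $\cC_{i+1}\ll\cC_i(U_{i+1}/U_i)^n\Theta$. The intersection of all $j$ sets is therefore covered by $\ll J\min\{U_1,\ell\}L^n\Theta^{j-1}$ cubes of side $\rho/L$. Summing over the scales gives \eqref{Aj}, because
\[
\sum_{\substack{U_1\le L\\U_1\text{ dyadic}}}\min\{U_1,\ell\}\,\big(\log(2L/U_1)\big)^{j-1}\ll\ell\,\big(\log(2+L/\ell)\big)^j\ll\ell(\log K)^k .
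\]

\medskip
\noindent{\bf Step 4: finding these conditions.}
For each $z\in\cZ$ fix $y(z)\in\cY$ with $z-y(z)\in\Z^{n+1}$. Put $m_j:=16(10K)^{j-1}$. We claim that if $\omega\in E'$, $1\le j\le k$ and $m_j\ell\le L\le T$, then
\begin{equation}\label{many}
\#\big\{z\in Z(\omega):\omega\in A_j(y(z),L)\big\}\ge\frac T{2\ell}.
\end{equation}
Suppose not. Then at least $T/(2\ell)$ points $z\in Z(\omega)$ fail this condition. The interval $[T/2,3T]$ is covered by at most $4T/L$ intervals of length $L$. One of them contains the times of at least $L/(8\ell)\ge2(10K)^{j-1}$ failing points. Apply Lemma~\ref{scales} to these times, with $8\ell$ in place of $\ell$, and let $z_0$ be the failing point with time $\tau_0$. The differences $z-z_0$ lie in $\cZ-y(z_0)$ and fit $\omega$. Hence $\omega\in A_j(y(z_0),L)$, which is a contradiction.

\medskip
\noindent{\bf Step 5: conclusion.}
There are three cases, according to the size of $T/\ell$.

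\medskip
\noindent{\it Case 1: $T/\ell<Km_1$.}
By (F1) and (F2) we have $\cC(E,\rho/T)\ll J\ell T^n$. Since $T\ll K\ell$,
\[
\hc(E)\ll J\ell\,T^{n-s}\rho^s\ll JK^{n-s}\ell^{\,h}\rho^s .
\]

\noindent{\it Case 2: $Km_j\le T/\ell<Km_{j+1}$ for some $1\le j<k$.}
Take $L:=T/K$. Let $W$ be the set of $z\in\cZ$ with time in $[T/2,3T]$ that fit some point of $A_j(y(z),L)$. For each $y\in\cY$, apply (F3) with $U=T$ to the coset $y+\Z^{n+1}$ and to each cube given by \eqref{Aj}. As $T\ge q_0$, this gives
\[
\#W\ll J\cdot J\ell L^n\Theta^{j-1}(\log K)^k\cdot T/q_0=JT^{n+1}\Theta^j(\log K)^k .
\]
By \eqref{many} and (F2), $\cC(E',\rho/T)\ll J\ell T^n\Theta^j(\log K)^k$. Since $T\ll K^{j+1}\ell$,
\[
\hc(E')\ll JK^{n-s}\,(K^{n-s}\Theta)^j(\log K)^k\,\ell^{\,h}\rho^s .
\]

\noindent{\it Case 3: $T/\ell\ge Km_k$.}
Take $L:=m_k\ell$. By \eqref{many}, the $J$ sets $A_k(y,L)$ cover $E'$. Since $L\ll K^{k-1}\ell$, we get from \eqref{Aj} that
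\[
\hc(E')\ll J^2\,(K^{n-s}\Theta)^{k-1}(\log K)^k\,\ell^{\,h}\rho^s .
\]

In each case \eqref{goal} follows from \eqref{Theta} and Step~2.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Put $n:=N-1$, $h:=N-s$ and $\kappa:=\min\{2,n/s\}$, in agreement with Proposition~\ref{flow}. Let $\cP_1:=\{Q\in\cP:Q_{11}=1\}$. Writing $Q=(1,\omega)$, we regard $\cP_1$ as an open subset of $\R^n$.

\subsection{The divergence case}\label{sec:div}

We may shrink $B$ so that its closure lies in $\cP$. By \eqref{GE}, applied to $\psi/C$, it is enough to show that $\cH^{s+1}(B\cap\cG(\psi))=\infty$ whenever \eqref{dyadic} diverges. This will also complete the proof of Theorem~\ref{gaps}. We use the classical observation that the values of a nearly rational form cluster.

Fix $\ve>0$, small in terms of $B$. Since \eqref{dyadic} diverges, $\psi$ is unbounded. For each integer $q\ge1$, let $r_q\ge2$ be the least dyadic number with $\ve\psi(r_q)\ge q$, and put $\Upsilon_q:=\ve/(qr_q^2)$. Then $r_q\to\infty$ and
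\[
\sum_{q\ge1}q^n\Upsilon_q^s\ \asymp\ \sum_{q\ge1}q^{n-s}\sum_{2^j\ge r_q}2^{-2sj}\ =\ \sum_{j\ge1}2^{-2sj}\sum_{q\le\ve\psi(2^j)}q^{n-s}\ =\ \infty .
\]
Write $Q\in B$ as $\lambda(1,\omega)$, and choose $C$ with $\lambda\le C$ and $|\omega|\le C-1$ throughout $B$. To each $A=(q,p)\in\Z^N$ with $q\ge1$ and $|p|\le Cq$ attach the line $\R A$ and the radius $\Upsilon_q$. We have $\dist(Q,\R A)\le C|\omega-p/q|$. So Theorem~G, with $\phi(q)=q\Upsilon_q^{s/n}/C$, verifies the hypothesis of Theorem~AB. Hence the set of $Q\in B$ with $\dist(Q,\R A)<\Upsilon_q$ for infinitely many $A$ has infinite $\cH^{s+1}$-measure.

Take such a $Q$, and such an $A$ with $q$ large. Then $|Q-A/t|<\Upsilon_q$ for some $t$, and comparing first entries shows that $t\asymp q$. In particular $t\ge1$. With constants independent of $\ve$,
\[
|tQ-A|\ll\ve r_q^{-2}\qquad\text{and}\qquad t\ll\ve\psi(r_q).
\]
For small $\ve$ it follows that $2t\le\psi(r_q)$, and that $tQ[m]$ differs from the integer $A[m]$ by less than $\frac14$ whenever $m\in\Z^d$ and $Q[m]\le r_q^2+2$. Define $r\ge r_q$ by $tr^2=\lceil tr_q^2\rceil+\frac14$. Then $Q$ takes no value in $[r^2,r^2+1/(2t)]$, and $1/(2t)\ge1/\psi(r)$. Thus $Q\in\cG(\psi)$, as required.

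\subsection{One dyadic range of frequencies}

From now on we assume \eqref{H}, which says that $2N\kappa<h(d/2-2)$. Fix $\gamma,\ve>0$ and $0<\eta<h$ such that
\begin{equation}\label{gamma}
\gamma<\frac d2-2,\qquad2N(\kappa+\ve)<\gamma(h-\eta).
\end{equation}
Since $\kappa>1$, we have in particular $\gamma h>2N>2s$.

\begin{lemma}\label{range}
Let $\cK\subset\cP_1$ be compact. For all $R,T\ge1$ and $\Phi>0$,
\[
\hc\Big\{Q\in\cK:\int_T^{2T}\cN_R(tQ)^{1/2}\,\frac{dt}t>\frac{R^{d/2-2}}\Phi\Big\}\ll\Phi^hR^{-2s}\min\{1,T/\Phi\}^\eta .
\]
\end{lemma}

\begin{proof}
Let $X\ge1$ run over dyadic numbers. Let $M_X(Q)$ be the largest size of a $1$-separated subset of $\{t\in[T,2T]:tQ\in F_{R,X}\}$. By Lemma~\ref{time}, the latter set has measure $\ll M_X(Q)X^2/R^2$. If $X$ is the least dyadic number with $tQ\in F_{R,X}$, then $\cN_R(tQ)\ll(R/X)^d$. Therefore
\[
\int_T^{2T}\cN_R(tQ)^{1/2}\,\frac{dt}t\ll R^{d/2-2}\sum_XX^{2-d/2}\,\frac{M_X(Q)}T .
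\]
The series $\sum_XX^{\gamma+2-d/2}$ converges. Hence, if $Q$ is in the set to be estimated, then $M_X(Q)\ge TX^\gamma/(C\Phi)$ for some $X$, where $C$ is a constant. As $M_X(Q)$ is then a positive integer,
\[
M_X(Q)\ge T/\ell_X,\qquad\text{where}\quad\ell_X:=\min\{T,\ C\Phi X^{-\gamma}\}.
\]
For each $X$, apply Proposition~\ref{flow} with $\rho=R^{-2}$, $\ell=\ell_X$ and the set $\cY$ of Lemma~\ref{cover}. The content to be estimated is
\[
\ll R^{-2s}\sum_X\big(X^{2N}(\log2X)^d\big)^{\kappa+\ve}\,\ell_X^{\,h}.
\]
Now $\ell_X^{\,h}\ll(\Phi X^{-\gamma})^{h-\eta}\min\{T,\Phi\}^\eta$, and the resulting sum over $X$ converges by \eqref{gamma}.
\end{proof}

\subsection{One dyadic range of radii}

\begin{lemma}\label{radius}
Let $\cK\subset\cP_1$ be compact. There is a constant $C_1\ge1$ such that, for $R\ge2$ and $1\le\Psi\le R^{2s/h}$,
\[
\hc\Big\{Q\in\cK:\sup_{0\le r\le2R}|P_Q(r)|>C_1\frac{R^{d-2}}\Psi\Big\}\ll\Psi^hR^{-2s}.
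\]
\end{lemma}

\begin{proof}
Since $2s/h<d/2-2$, we have $R^{d/2}\log R\ll R^{d-2}/\Psi$. By Lemma~\ref{smoothing}, it suffices to show that
\begin{equation}\label{need}
\int_{1/R}^\Psi\cN_R(tQ)^{1/2}\,\frac{dt}t\ll\frac{R^{d/2-2}}\Psi
\end{equation}
for all $Q\in\cK$ outside a set of content $\ll\Psi^hR^{-2s}$.

\medskip
\noindent{\it The range $t\ge1$.}
Put $\delta:=\eta/(2h)$. For each dyadic $T\in[1,\Psi]$, apply Lemma~\ref{range} with $\Phi=\Psi(\Psi/T)^\delta$. The exceptional sets have total content
\[
\ll\Psi^hR^{-2s}\sum_T(T/\Psi)^{\eta/2}\ll\Psi^hR^{-2s}.
\]
Outside them, the integral over $[1,\Psi]$ is at most $R^{d/2-2}\Psi^{-1}\sum_T(T/\Psi)^\delta\ll R^{d/2-2}/\Psi$.

\medskip
\noindent{\it The range $t\le1$.}
Here we pass to the inverse form. Put $a:=(Q^{-1})_{11}$ and $Q^*:=a^{-1}Q^{-1}$. Since $Q_{11}=1$, the Cauchy--Schwarz inequality gives $a\ge1$, and $a$ is bounded on $\cK$. The map $Q\mapsto Q^*$ is a smooth involution of $\cP_1$. It is therefore a bi-Lipschitz map of $\cK$ onto a compact set $\cK^*$, and it changes contents by at most a constant factor.

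Let $U\in[1,R]$ be dyadic and let $1/(2U)\le t\le1/U$. If $|x|\le R$ and $|tQx-y|\le1/R$, then $|y|\ll R/U$ and $|t^{-1}Q^{-1}y-x|\ll U/R$. By \eqref{stable}, $\cN_R(tQ)\ll\cN_{R/U}(at^{-1}Q^*)$. Substituting $t'=a/t$, we get
\[
\int_{1/(2U)}^{1/U}\cN_R(tQ)^{1/2}\,\frac{dt}t\ll\int_{aU}^{2aU}\cN_{R/U}(t'Q^*)^{1/2}\,\frac{dt'}{t'}.
\]
The interval $[aU,2aU]$ is covered by $O(1)$ intervals $[T,2T]$ with $T\ge1$, which can be chosen independently of $Q$. On each of them apply Lemma~\ref{range} to $\cK^*$, with $R/U$ in place of $R$ and with $\Phi=\Psi U^{-\gamma}$. Since $\gamma h>2s$, the exceptional sets have total content
\[
\ll\Psi^hR^{-2s}\sum_UU^{2s-\gamma h}\ll\Psi^hR^{-2s}.
\]
Outside them, the integral over $[1/R,1]$ is $\ll R^{d/2-2}\Psi^{-1}\sum_UU^{\gamma+2-d/2}\ll R^{d/2-2}/\Psi$. This proves \eqref{need}.
\end{proof}

\subsection{The convergence case}

Suppose that \eqref{dyadic} converges. Replacing $\psi$ by $\max\{\psi,1\}$, we may assume that $\psi\ge1$. Let $\cK\subset\cP_1$ be compact. For $R=2^j$ put $\Psi_j:=C_1\psi(2R)$, and let $A_j$ be the set in Lemma~\ref{radius} with $\Psi=\Psi_j$. The series $\sum_j\Psi_j^h2^{-2sj}$ converges. In particular $\Psi_j\le R^{2s/h}$ for large $j$, so the lemma applies and $\sum_j\hc(A_j)<\infty$.

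For $R\le r\le2R$ we have $r^{d-2}/\psi(r)\ge C_1R^{d-2}/\Psi_j$. Hence $\cK\cap\cE(\psi)\subset\limsup_jA_j$. By \eqref{cantelli}, and since $\cK$ is arbitrary,
\begin{equation}\label{section}
\cH^s\big(\cP_1\cap\cE(\psi)\big)=0 .
\end{equation}

It remains to restore the scaling. For $\lambda>0$ we have $P_{\lambda Q}(r)=P_Q(r/\sqrt\lambda)$. So if $Q\in\cP_1$ and $\lambda Q\in\cE(\psi)$, then $Q\in\cE(\psi_k)$ for some integer $k\ge1$, where $\psi_k(r):=k\psi(kr)$. The series \eqref{dyadic} converges for each $\psi_k$, so \eqref{section} holds for each $\psi_k$. Thus $\cE(\psi)$ lies in the image of $(0,\infty)\times E$ under the smooth map $(\lambda,Q)\mapsto\lambda Q$, for some set $E\subset\cP_1$ with $\cH^s(E)=0$. The product of a unit interval with a set of diameter $\delta\le1$ is covered by $O(1/\delta)$ sets of diameter $\delta$. Therefore $\cH^{s+1}(\cE(\psi))=0$, and Theorem~\ref{main} is proved.\hfill$\square$

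\end{document}
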